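\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\def\R{{\mathbb R}}
\def\SS{{\mathbb S}}
\def\e{{\varepsilon}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cD{{\mathcal D}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\cE{{\mathcal E}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Variational waves beyond the weak null condition]{Global conservative solutions of variational \\ wave equations in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quasilinear wave equations in $3+1$ dimensions that arise from a Lagrangian $\frac12 g^{\mu\nu}(u)\partial_\mu u\partial_\nu u$. The model case is the liquid crystal equation $\partial_t^2u=c(u)\nabla\cdot(c(u)\nabla u)$. Unless the null condition holds, these equations violate the weak null condition, and small solutions become singular. For small compactly supported Gevrey data, with no symmetry or genericity assumption, we prove that the solution continues through its singularities as a global, H\"older continuous, energy conserving weak solution. We also prove that the asymptotic equation still governs the solution after the blow-up: near the light cone, it approaches a conservative solution of the Hunter--Saxton equation.
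\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\begin{quote}
\tableofcontents
\end{quote}

\section{Introduction}

This paper concerns small solutions of quasilinear wave equations in $3+1$ dimensions after the time at which they cease to be smooth. Our model is the variational wave equation
\begin{equation}\label{model}
\partial_t^2u-c(u)\,\nabla\cdot\big(c(u)\nabla u\big)=0,\qquad c(0)=1,\quad c'(0)\neq0,
\end{equation}
which comes from the theory of nematic liquid crystals \cite{HS,GHZ}.

\smallskip
\subsubsection*{Background and the Weak Null Condition}
Quadratic wave equations in three space dimensions have small solutions for exponentially long times \cite{JK,Li90}, provided undifferentiated factors enter only through the coefficients. Under the null condition these solutions are global \cite{Kl,Ch86}. H\"ormander \cite{Ho} attached to each equation an \emph{asymptotic equation}, obtained from the ansatz
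\begin{equation}\label{ansatz}
u(t,x)\approx r^{-1}U(s,q,\omega),\qquad r=|x|,\quad s=\log r,\quad q=t-r,\quad \omega=x/r.
\end{equation}
The \emph{weak null condition} of Lindblad and Rodnianski \cite{LR} asks that the asymptotic equation have global smooth solutions with at most exponential growth. Behind it is the principle that the asymptotic equation determines the global behavior of $u$.

The principle has been confirmed for the equation $\partial_t^2u=(1+u)\Delta u$. Global existence is due to Alinhac \cite{Al03} and Lindblad \cite{Li08}, and convergence to a solution of the asymptotic equation to Deng and Pusateri \cite{DP}; see also Yu \cite{Yu}. Keir \cite{Ke} proved global existence for a large class of systems. Kadar \cite{Ka} showed that the principle can fail when undifferentiated semilinear terms are present.

All the positive results just quoted are about smooth solutions, and this excludes the basic variational examples. To make the equation of \cite{DP} variational one adds $\frac12|\nabla u|^2$ to its right-hand side, which gives \eqref{model} with $c^2=1+u$. The asymptotic equation then becomes, after a change of scale, the Hunter--Saxton equation
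\begin{equation}\label{HS0}
\partial_q(\partial_sU+U\partial_qU)=\tfrac12(\partial_qU)^2 .
\end{equation}
Its smooth solutions break down, so the weak null condition fails. However, \eqref{HS0} has global \emph{weak} solutions that conserve energy \cite{HS,BZZ}. The principle therefore suggests that \eqref{model} has global weak solutions too, and that \eqref{HS0} describes them for all time.

\smallskip
\subsubsection*{Motivation and results}
In one space dimension \eqref{model} is well understood. Glassey, Hunter and Zheng \cite{GHZ} proved that singularities form. Zhang and Zheng \cite{ZZ} constructed global weak solutions, and Bressan and Zheng \cite{BZ} constructed global conservative ones; see also \cite{HR}, and \cite{BCZ} for uniqueness. These methods use the two families of characteristic curves. In higher dimensions they have been applied under spherical symmetry \cite{DHW}. Without symmetry, we know of no earlier result that continues a solution of \eqref{model} conservatively beyond its first singularity.

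The corresponding question for shock-forming equations is a central problem of the subject. There is a theory of the first singularity \cite{Al99,Ch07}, of the maximal classical development \cite{ASY}, of the local continuation in a restricted model \cite{Ch19}, and of the late-time stability of shocks that are already present \cite{GR}. To our knowledge these stages have not been joined, without symmetry, into one evolution that starts from smooth data and lasts for all time.

We construct such an evolution for \eqref{model}, and for every Lagrangian $\frac12g^{\mu\nu}(u)\partial_\mu u\partial_\nu u$ with $g$ analytic and Lorentzian. The data are small, compactly supported, and of Gevrey class $3/2$. Theorem \ref{th1} gives a global weak solution that is H\"older continuous, smooth off a closed null set, and satisfies the local conservation law of energy. Theorem \ref{th2} shows that every nontrivial solution in this family does become singular. It also shows that \eqref{ansatz} holds as $t\to\infty$, with a conservative Hunter--Saxton profile and an error smaller by a power of $t$. Thus global existence and nonlinear asymptotics of the kind proved in \cite{Al03,Li08,DP} hold for a class of equations that violate the weak null condition.

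\smallskip
\subsubsection*{Organization of the paper}
Section \ref{secsetup} contains the statements and an outline of the argument. Section \ref{secpre} collects the Gevrey estimates and introduces the variables in which the equation is regular. Theorem \ref{th1} is proved in Section \ref{secproof1}, by an induction based on the three lemmas of Subsection \ref{secmain}. Theorem \ref{th2} is proved in Section \ref{secproof2}.

\bigskip
\section{Set up and statements}\label{secsetup}

\subsection{The equation and conservative solutions}
Let $g^{\mu\nu}(u)$, $0\le\mu,\nu\le3$, be symmetric and real analytic near $u=0$, with $g(0)=\mathrm{diag}(1,-1,-1,-1)$. A dot denotes $d/du$. We consider
\begin{equation}\label{eq}
\cP(u):=\partial_\mu\big(g^{\mu\nu}(u)\partial_\nu u\big)-\tfrac12\dot g^{\mu\nu}(u)\partial_\mu u\,\partial_\nu u=0,
\qquad (u,\partial_tu)|_{t=2}=(\e\varphi_0,\e\varphi_1).
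\end{equation}
The functions $\varphi_0,\varphi_1$ are fixed and satisfy, for some $C_0$ and all multi-indices $\kappa$,
\begin{equation}\label{data}
\operatorname{supp}\varphi_i\subset\{|x|\le1\},\qquad |\nabla^\kappa\varphi_i|\le C_0^{|\kappa|+1}(|\kappa|!)^{3/2}.
\end{equation}
The equation is invariant under translations and under $u(t,x)\mapsto u(At,Ax)$, so the initial time and the size of the support are only normalizations. They place the solution in $\{q\ge1\}$.

Smooth solutions satisfy $\partial_\mu\cE^\mu=0$, where
\begin{equation*}
\cE^0=\tfrac12g^{00}(\partial_tu)^2-\tfrac12g^{ij}\partial_iu\,\partial_ju,\qquad \cE^i=g^{i\nu}\partial_\nu u\,\partial_tu .
\end{equation*}

\begin{definition}
A \emph{conservative solution} on an open set is a continuous function $u\in H^1_{\rm loc}$ such that $\cP(u)=0$ and $\partial_\mu\cE^\mu=0$ in the sense of distributions.
\end{definition}

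Put $G(\omega)=\dot g^{\mu\nu}(0)\widehat\omega_\mu\widehat\omega_\nu$, where $\widehat\omega=(1,-\omega)$. For \eqref{model}, $G=-2c'(0)$. The asymptotic equation of \eqref{eq} and its energy law are
\begin{equation}\label{HS}
\partial_q\big(2\partial_sU+GU\partial_qU\big)=\tfrac12G(\partial_qU)^2,\qquad
2\partial_s\big((\partial_qU)^2\big)+\partial_q\big(GU(\partial_qU)^2\big)=0 .
\end{equation}
The identity $G\equiv0$ is the null condition, and in that case small solutions are global and smooth \cite{Kl,Ch86}. \emph{We assume throughout that $G\not\equiv0$.}

Let $u^{\rm lin}$ be the free wave with data $(\varphi_0,\varphi_1)$ at $t=2$, and let $F(q,\omega)$ be its Friedlander radiation field. We recall from \cite[Section 6.2]{Ho} that $F$ is smooth, that $F$ and $u^{\rm lin}$ are supported in $1\le q\le3$, and that
\begin{equation}\label{fried}
r\,\partial_tu^{\rm lin}=\partial_qF(q,\omega)+O(r^{-1})\qquad\text{as } r\to\infty .
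\end{equation}
Moreover, $F\equiv0$ only if the data vanish.

\subsection{Notation}\label{secnot}
Latin indices run from $1$ to $3$, $\partial=(\partial_t,\nabla)$, and $\Box=\partial_t^2-\Delta$. The letter $Z$ denotes a translation, a rotation, a Lorentz boost, or the scaling field $t\partial_t+x\cdot\nabla$.

We also work in a space with coordinates $(y,x)\in\R\times(\R^3\setminus\{0\})$. There $\nabla$ and $\partial_i$ act in $x$ at fixed $y$. We set
\[
\tau=y+\log r,\qquad X_0=r\partial_r,\qquad X_1=\partial_y-r\partial_r,
\]
and let $X_2,X_3,X_4$ be the rotations. In the coordinates $(\tau,y,\omega)$, the fields $X_0$ and $X_1$ are the first two coordinate derivatives. A \emph{slice} is a level set of $\tau$. The fields $X_1,\dots,X_4$ are tangent to the slices.

We write $Z^I$, $X^I$ for words of length $|I|$. Given a large parameter $K$ and a positive function $m$, the notation $f=\cO(m)$ means that
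\begin{equation}\label{defO}
|Z^If|\le m\,K^{C(|I|+1)}(|I|!)^{3/2}\qquad\text{for all } I,
\end{equation}
with an exponent $C$ that depends only on $g$. For functions of $(y,x)$ we use $X_0,\dots,X_4$ in place of $Z$, and on a slice we use $X_1,\dots,X_4$. All cutoff functions are fixed functions of Gevrey class $3/2$.

\subsection{Statements of the main results}

\begin{theorem}[Global conservative solutions]\label{th1}
Let $\varphi_0,\varphi_1$ satisfy \eqref{data}. There is $\e_0>0$ such that, for $0<\e\le\e_0$, the problem \eqref{eq} has a conservative solution $u$ for all $t\ge2$. It is smooth near $t=2$, is supported in $\{q\ge1\}$, and has the following properties.
\begin{itemize}
\item[(i)] It is locally H\"older continuous with exponent $1/2$, and $|u(t,x)|\le C\e t^{-1/3}$.
\item[(ii)] It is smooth outside a closed set of measure zero.
\item[(iii)] $\int\cE^0(t,x)\,dx=\int\cE^0(2,x)\,dx$ for almost every $t\ge2$.
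\end{itemize}
\end{theorem}

\begin{theorem}[Singularities and nonlinear asymptotics]\label{th2}
Suppose that $(\varphi_0,\varphi_1)\ne(0,0)$, and let $u$ be the solution constructed in Theorem \ref{th1}.
\begin{itemize}
\item[(i)] For small $\e$ there is $T_\e<\infty$ such that, on $\{2\le t<T_\e\}$, $u$ is smooth and $\partial_tu$ is unbounded. Moreover,
\begin{equation}\label{lifespan}
\lim_{\e\to0}\e\log T_\e=\frac{4}{\max(-G\,\partial_qF)}\in(0,\infty).
\end{equation}
\item[(ii)] There are $\gamma=\gamma(g)>0$ and a continuous function $\cU(s,q,\omega)$ on $\R\times\R\times\SS^2$ with the following properties. For each $\omega$, $\partial_q\,\cU\in L^2_{\rm loc}$ and $\cU$ satisfies both equations in \eqref{HS} in the sense of distributions. For $r$ sufficiently large, depending on $\e$,
\begin{equation}\label{asy}
\big|u(t,x)-r^{-1}\,\cU(\log r,t-r,\omega)\big|\le r^{-1-\gamma}\qquad\text{if } |t-r|\le r^\gamma .
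\end{equation}
\end{itemize}
\end{theorem}

Some remarks on these statements follow.
\setlength{\leftmargini}{2em}
\begin{itemize}
\item[-] Nothing is assumed about the geometry of the singular set. The proof does not need to locate or classify the singularities.

\smallskip
\item[-] The profile $\cU$ is given explicitly in \eqref{profile}--\eqref{profile2} in terms of two functions on $\R\times\SS^2$, which play the role of scattering data.

\smallskip
\item[-] Formulas like \eqref{lifespan} go back to John and H\"ormander \cite{Ho}. For related equations they were proved under a nondegeneracy assumption in \cite{Al99,DWY}. We include \eqref{lifespan} to show that the solutions of Theorem \ref{th1} are really singular.

\smallskip
\item[-] We leave two questions open. The first is whether \eqref{data} can be relaxed to $\varphi_i\in C_0^\infty$; our estimates lose derivatives at the singular set. The second is uniqueness among conservative solutions for $t>T_\e$.
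\end{itemize}

\subsection{Ideas and structure of the proof}
The argument has three steps.

\smallskip
{\it Step 1: Regular variables}. We label outgoing characteristic surfaces by $y$, write them as $t=\Theta(y,x)$, and put $w(y,x)=u(\Theta(y,x),x)$. Such coordinates are standard in the study of blow-up \cite{Al99,Ch07}; see also \cite{Yu}. We then factor
\[
\partial_y\Theta=a^2,\qquad \partial_yw=ab,\qquad\text{so that}\quad \partial_tu=b/a .
\]
This square root is known to linearize the Hunter--Saxton equation \cite{Le}, and it is related to the energy variables of \cite{BZ}. Our observation is that it also regularizes the full equation \eqref{eq}: the system \eqref{R} for $(\Theta,w,a,b)$ has no singular coefficient. A singularity of $u$ is a zero of $a$. Since $a^2\ge0$, the surfaces never cross, and $u$ remains single valued.

\smallskip
{\it Step 2: The wave zone}. The new system is block triangular with three symmetric hyperbolic blocks. In the spirit of Leray and Ohya \cite{LO}, we solve it in the Gevrey class $3/2$. After rescaling, all its nonlinear terms carry a factor $r^{-1/2}$. So, starting from $r\approx A^{20}$, we can solve it for all later times on the surfaces that start in $\{q\lesssim A\}$.

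\smallskip
{\it Step 3: Induction on scales}. Singularities may appear on every outgoing cone, so no fixed $A$ suffices. However, on $q\approx A$ the solution rescaled by $A$ has size about $A^{-1/2}$. The almost global existence theory then extends it smoothly to $\{q\gtrsim A\}$, up to a time that is any fixed power of $A$. This is long enough to start a new wave zone of width $A^N$. The Gevrey constant worsens from $K$ to $K^N$ in one step, so the relation $K=A^\eta$ is preserved and the process can be repeated.

\bigskip
\section{Gevrey bounds and characteristic variables}\label{secpre}

\subsection{Gevrey calculus}
A \emph{unit chart} at a point is a chart in which the vector fields of Subsection \ref{secnot} span the tangent space uniformly, and have coefficients that extend to bounded holomorphic functions on a polydisc of fixed size. For the fields $X$ we use $(\tau,y,\omega)$, with a fixed finite atlas of $\SS^2$. For the fields $Z$ on $\{q\ge1/2\}$ we use $(t,x)/t_0$ at a point $(t_0,x_0)$ with $r\le q$, and $(\log r,\log q,\omega)$ at a point with $r\ge q$. The last is a unit chart because, in the coordinates $(r,q,\omega)$,
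\begin{equation}\label{fields}
\begin{gathered}
\partial_t=\partial_q,\qquad \nabla+\omega\partial_t=\omega\partial_r+r^{-1}\nabla_\omega,\qquad t\partial_t+x\cdot\nabla=r\partial_r+q\partial_q,\\
x\partial_t+t\nabla=\omega\big((r+q)\partial_r-q\partial_q\big)+(1+q/r)\nabla_\omega .
\end{gathered}
\end{equation}
Dilations map these charts to one another. Powers of $t$, $q$, $e^y$, and of $r$ when $r\gtrsim q$, are $\cO$ of themselves.

\begin{lemma}\label{lemG}
The following statements hold pointwise.
\begin{itemize}
\item[(i)] $f=\cO(m)$ if and only if the derivatives of $f$ in a unit chart satisfy \eqref{defO}.
\item[(ii)] If $f_1=\cO(m_1)$ and $f_2=\cO(m_2)$, then $Zf_1=\cO(m_1)$ and $f_1f_2=\cO(m_1m_2)$. If $H$ is analytic, $H(\omega,0)=0$, and $m_1\le K^{-C}$ with $C$ large enough, then $H(\omega,f_1)=\cO(m_1)$.
\item[(iii)] Let $\Psi$ be a map whose differential in unit charts is $\cO(1)$. If $f=\cO(m)$, then $f\circ\Psi=\cO(m\circ\Psi)$. If $(d\Psi)^{-1}$ is bounded, then the differential of the local inverse is $\cO(1)$.
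\item[(iv)] Let $Y$ be a smooth solution of $\partial_0Y=\sum_{j\ge1}M^j(z,Y)\partial_jY+M(z,Y)Y$. Suppose that the coefficients are holomorphic and bounded for $|z-z_0|\le c$ and $|Y|\le4m$, and that $|\partial^\kappa Y(z_0)|\le mK^{|\kappa|}(|\kappa|!)^{3/2}$ whenever $\kappa_0=0$. Then $Y=\cO(m)$ at $z_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $|\partial^\kappa f(z_0)|\le mK^{|\kappa|}(|\kappa|!)^{3/2}$ for all $\kappa$. Then the Taylor polynomial of $f$ of degree $k\geq1$ is bounded by $2m$ on the polydisc of radius $c/(K\sqrt k)$. Conversely, suppose that for each $k$ the $k$-jet of $f$ is that of a holomorphic function bounded by $m$ on the polydisc of radius $1/(K\sqrt k)$. Then Cauchy's inequalities give the same Gevrey bounds with $CK$ in place of $K$.

In each statement, the $k$-jet of the result depends only on the $k$-jets or $(k+1)$-jets of the inputs. We may therefore replace the inputs by their Taylor polynomials. This proves (ii) for chart derivatives. In (iii), the first and second derivatives of the Taylor polynomial of $\Psi$ are bounded by $K^C$ on a polydisc of radius $K^{-C}k^{-1/2}$. So the composition and the inverse are holomorphic on a polydisc of radius $K^{-C'}k^{-1/2}$. For (iv), divide $Y$ by $m$, dilate the polydisc to unit size, and apply the Cauchy--Kovalevskaya theorem, whose constants depend only on the bounds for the coefficients.

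For (i), Cauchy's inequality on $k$ nested polydiscs bounds a word of length $k$ by $(Ck/\rho)^k$ times the supremum on a polydisc of radius $\rho$. In the other direction, choose a basis $Z_1,\dots,Z_d$ among the fields. The derivatives at $h=0$ of $f(e^{h_1Z_1}\cdots e^{h_dZ_d}z_0)$ are words applied to $f$, and (iii) allows us to return to the unit chart.
\end{proof}

For $0<\lambda\le1$ and nonnegative sequences $f=(f_k)_{k\geq0}$, $h=(h_k)_{k\geq 0}$, define
\[
[f]_m=\sum_{k\ge0}\frac{\lambda^k(k+1)^m}{(k!)^{3/2}}f_k,\qquad
(f*h)_k=\sum_{j=0}^k\binom kjf_jh_{k-j},\qquad
(f\sharp h)_k=\sum_{j=1}^k\binom kjf_jh_{k-j+1}.
\]
The operations $*$ and $\sharp$ bound products and commutators.

\begin{lemma}\label{lemseq}
For $m\ge0$ we have
\begin{gather*}
[f*h]_m\lesssim[f]_m[h]_0+[f]_0[h]_m,\qquad [(f_{k+1})_k]_m\le\lambda^{-1}[f]_{m+3/2},\\
[f\sharp h]_m\lesssim\lambda^{-1}\big([f]_m[h]_1+[f]_0[h]_{m+1}\big).
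\end{gather*}
The estimates for $*$ and $\sharp$ remain true if all the sums $[\,\cdot\,]$ are restricted to $k\le k_0$.
\end{lemma}

\begin{proof}
The first two estimates follow from the definitions. For the third, put $l=k-j+1$. If $1\le j\le k$, then $l\le k$ and $\binom kj\ge l$. Hence $\binom kj(k!)^{-3/2}\le l\,(j!\,l!)^{-3/2}$.
\end{proof}

\subsection{The regularized system}
For functions $\Theta,w,a,b$ of $(y,x)$ we set
\[
\Phi(y,x)=(\Theta(y,x),x),\qquad p=\nabla\Theta,\qquad v=\nabla w,\qquad \xi=(1,-p),
\]
\[
\ell^i=g^{i\nu}(w)\xi_\nu,\qquad \dot\ell^i=\dot g^{i\nu}(w)\xi_\nu,\qquad \Gamma=\dot g^{\mu\nu}(w)\xi_\mu\xi_\nu .
\]
The \emph{regularized system} is
\begin{equation}\label{R}
\begin{gathered}
\partial_y\Theta=a^2,\qquad \partial_yw=ab,\qquad g^{\mu\nu}(w)\xi_\mu\xi_\nu=0,\\
4\,\ell\cdot\nabla a=\Gamma b,\qquad
2\,\ell\cdot\nabla b+(\nabla\cdot\ell)\,b+a\big(g^{ij}\partial_iv_j+\tfrac12\dot g^{ij}v_iv_j\big)=0 .
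\end{gathered}
\end{equation}

\begin{lemma}\label{lempush}
Let $B$ be open, let $y_0<y_1$ be smooth functions on $B$, and let $(\Theta,w,a,b)$ be a smooth solution of \eqref{R} on $\{x\in B,\ y_0(x)\le y\le y_1(x)\}$. Suppose that $a\ne0$ almost everywhere. Then $u\circ\Phi=w$ defines a conservative solution on
\[
\{x\in B,\ \Theta(y_0(x),x)<t<\Theta(y_1(x),x)\}.
\]
It is locally $C^{1/2}$. Off the relatively closed null set $\Phi(\{a=0\})$ it is smooth, and
\begin{equation}\label{du}
(\partial u)\circ\Phi=\frac ba\,\xi+(0,v).
\end{equation}
\end{lemma}

\begin{proof}
The function $\Theta$ is nondecreasing in $y$, and by the Cauchy--Schwarz inequality
\begin{equation}\label{holder}
|w(y',x)-w(y,x)|^2\le\big(\Theta(y',x)-\Theta(y,x)\big)\int_y^{y'}b^2,\qquad y\le y'.
\end{equation}
So $u$ is well defined. It is locally $C^{1/2}$ by \eqref{holder}, since $w$ and $\Theta$ are smooth in $x$. The Jacobian of $\Phi$ is $a^2$. Hence $\Phi(\{a=0\})$ is a null set, and \eqref{du} holds off this set by the chain rule. The right-hand side of \eqref{du} is locally square integrable for the measure $a^2dy\,dx$.

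Let $\varphi$ be a test function. Then $\widetilde\varphi=\varphi\circ\Phi$ has compact support in the interior of the domain, and for a locally integrable current $J$ we have
\begin{equation}\label{piola}
\int J^\mu\partial_\mu\varphi\,dt\,dx=\int\big((\xi_\mu J^\mu)\,\partial_y\widetilde\varphi+a^2J^i\,\partial_i\widetilde\varphi\big)\,dy\,dx .
\end{equation}
First let $J$ be $u$ times a constant vector. Integrating by parts and using $\partial_yp=\nabla a^2$, we see that \eqref{du} gives the weak derivative of $u$. Thus $u\in H^1_{\rm loc}$.

Let $Q$ denote the left-hand side of the last equation in \eqref{R}. For $J^\mu=g^{\mu\nu}\partial_\nu u$, the eikonal equation gives $\xi_\mu J^\mu=\ell\cdot v$ and $a^2J^i=ab\,\ell^i+a^2g^{ij}v_j$. Both are smooth. Since $\partial_y\ell^i=ab\,\dot\ell^i-g^{ij}\partial_ja^2$ and $\partial_yv=\nabla(ab)$,
\begin{align*}
\partial_y(\xi_\mu J^\mu)+\partial_i(a^2J^i)&=2b\,\ell\cdot\nabla a+ab\,\dot\ell\cdot v+\tfrac12a^2\dot g^{ij}v_iv_j+aQ\\
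&=\tfrac12\Gamma b^2+ab\,\dot\ell\cdot v+\tfrac12a^2\dot g^{ij}v_iv_j .
\end{align*}
Where $a\neq0$ this equals $\frac12a^2\dot g^{\mu\nu}\partial_\mu u\partial_\nu u$. By \eqref{piola}, $\cP(u)=0$.

Finally, $\xi_\mu\cE^\mu=-\frac12g^{ij}v_iv_j$ and $a^2\cE^i=b^2\ell^i+ab\,g^{ij}v_j$. These are smooth as well, and $\partial_y(\xi_\mu\cE^\mu)+\partial_i(a^2\cE^i)=bQ=0$. This is the energy law.
\end{proof}

\bigskip
\section{Proof of Theorem \ref{th1}: Global Conservative Solutions}\label{secproof1}

We state three lemmas, prove them in turn, and combine them in Subsection \ref{secind}.

\subsection{The main lemmas}\label{secmain}
For functions of $(t,x)$ supported in $\{q\ge1\}$, put
\[
\|\phi\|_*=\sum_{|J|\le6}\|Z^J\phi(t)\|_{L^2},\qquad E(\phi)=\|\partial\phi\|_* .
\]
The first lemma is a Gevrey version of almost global existence.

\begin{lemma}[The interior]\label{lemI}
There are $c,C>0$ such that the following holds. Let $T\ge3$, $K\ge1$ and $\delta K\log T\le c$. Consider $\cP(u)=f$, where $f$ and the data at $t=2$ are smooth and supported in $\{q\ge1\}$. Suppose that for all $I$ and all $t\in[2,T]$,
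\[
E(Z^Iu)(2)+t\log T\,\|Z^If\|_*\le\delta K^{|I|}(|I|!)^{3/2},
\]
where the time derivatives at $t=2$ are computed from the equation. Then there is a smooth solution for $2\le t\le T$, supported in $\{q\geq1\}$, and $E(Z^Iu)\le C\delta(CK)^{|I|}(|I|!)^{3/2}$. In particular $u=\cO(\delta q^{1/2}/t)$.
\end{lemma}

Cauchy data for \eqref{R} on a slice consist of the values of $(\Theta,w,p,v,a,b)$. We call them \emph{admissible} if $(a,b)\ne(0,0)$ everywhere, $g^{\mu\nu}(w)\xi_\mu\xi_\nu=0$, and
\begin{equation}\label{adm}
d\Theta=a^2dy+p\cdot dx,\qquad dw=ab\,dy+v\cdot dx\qquad\text{along the slice.}
\end{equation}
The zero solution corresponds to $\Theta=r+e^y$ and $a=e^{y/2}$. We measure the deviation from it by
\begin{equation}\label{scaled}
\begin{gathered}
\Theta=r+e^y+\theta,\qquad a=e^{y/2}+\alpha,\qquad b=r^{-1}\beta,\\
w=r^{-1/2}W,\qquad v=r^{-3/2}V,\qquad p=\omega+r^{-1/2}P,
\end{gathered}
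\end{equation}
and we group the unknowns in three blocks:
\[
Y=(Y_1,Y_2,Y_3),\qquad Y_1=(\beta,V,W),\quad Y_2=P,\quad Y_3=\alpha .
\]
Data or solutions are \emph{trivial} where $Y=0$ and $\theta=0$. For large $A$ let
\[
\cS(A)=\{\tau=20\log A,\ e^y\le20A\},\qquad \cD(A)=\{\tau\ge20\log A,\ e^y\le20A\}.
\]

\begin{lemma}[The wave zone]\label{lemW}
There is $\eta_0>0$ such that the following holds if $A$ is large and $\log A\le K\le A^{\eta_0}$. Let admissible data be given on $\cS(A)$, trivial for $y\le0$, such that
\begin{equation}\label{Wdata}
|X^IY|+e^{-y/2}|X^I(\theta,rw)|\le K^{|I|+1}(|I|!)^{3/2}
\end{equation}
for all words in $X_1,\dots,X_4$. Then \eqref{R} has a smooth solution on $\cD(A)$ with these data. It is trivial for $y\le0$, and it satisfies $(a,b)\ne(0,0)$ everywhere and $a\ne0$ almost everywhere. Moreover,
\begin{gather}
Y=\cO(1),\qquad \theta=\cO(e^{y/2}),\qquad rw=\cO(e^{y/2})\qquad\text{for }\tau\le K,\label{W1}\\
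|X_0\beta|+\big|X_0a-\tfrac14G\beta\big|\le e^{-\tau/3}\qquad\text{on }\cD(A).\label{W2}
\end{gather}
\end{lemma}

The last lemma produces data for \eqref{R} from a smooth solution of \eqref{eq}. We say that admissible data are \emph{induced} by $u$ on a part of a slice if $u$ is smooth near the image of that part under $\Phi$, the image is spacelike for $g(u)$, and
\begin{equation}\label{induced}
a>0,\qquad w=u\circ\Phi,\qquad b=a\,(\partial_tu)\circ\Phi,\qquad v=(\nabla u)\circ\Phi+p\,(\partial_tu)\circ\Phi .
\end{equation}

\begin{lemma}[Induced data]\label{lemD}
Let $0<\sigma\le1$. Consider a part of a slice on which $y\geq0$, $r\ge2e^y$ and $\sigma e^{-y/2}\le K^{-C}$, with $C$ large enough. Let $\theta=\cO(\sigma e^{y/2})$ be given there, and put $\Theta=r+e^y+\theta$. Let $u=\cO(\sigma q^{1/2}/t)$ be smooth near the image of $\Phi$. Then there are unique data with this $\Theta$ that are induced by $u$ and have $p$ close to $\omega$. They satisfy $Y=\cO(\sigma)$ and $rw=\cO(\sigma e^{y/2})$.
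\end{lemma}

\subsection{Proof of Lemma \ref{lemI}}
For $t\ge2$ and $\phi$ supported in $\{q\ge1\}$ we use the Klainerman--Sobolev inequality, its integrated form, and Lindblad's Hardy inequality \cite{Ho,Li90}:
\begin{gather}
q^{1/2}|\partial Z^J\phi|+q^{-1/2}|Z^J\phi|\lesssim t^{-1}E(\phi)\quad(|J|\le4),\label{KS}\\
\|q^{-1}Z^J\phi\|_{L^2}\lesssim E(\phi)\quad(|J|\le6).\label{hardy}
\end{gather}
We also use $q|\partial\phi|\lesssim\max_Z|Z\phi|$. Together these give
\begin{equation}\label{bil}
\begin{gathered}
E(\phi\psi)\lesssim E(\phi)E(\psi),\qquad \|\partial\phi\,\partial\psi\|_*\lesssim t^{-1}E(\phi)E(\psi),\\
\|\phi\,\partial^2\psi\|_*\lesssim t^{-1}E(\phi)\big(E(\psi)+\max_ZE(Z\psi)\big).
\end{gathered}
\end{equation}
For instance, in a term $Z^{J_1}\phi\,\partial^2Z^{J_2}\psi$ we trade one derivative for $q^{-1}Z$. We then apply \eqref{KS} to $\phi$ if $|J_1|\le4$, and otherwise \eqref{hardy} to $\phi$ and \eqref{KS} to $\psi$. The quantity $E(Z\psi)$ is needed only when $|J_2|=6$.

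Let $h=g(u)-g(0)$. Then $\cP(u)=\Box u+\mathcal B(h,u)$, where
\[
\mathcal B(h,u)=h^{\mu\nu}\partial_\mu\partial_\nu u+\tfrac12\partial_\mu h^{\mu\nu}\partial_\nu u .
\]
For each $Z$ there is a constant $c_Z$ with $(Z+c_Z)\Box=\Box Z$. Put $\widehat Z=Z+c_Z$, and let $\mathcal L_Z$ be the Lie derivative plus $c_Z$. Thus $\mathcal L_Z-Z$ is a constant linear map on tensors. Since the fields are affine,
\[
\Box Z^Iu+\sum_{I=I_1\sqcup I_2}\mathcal B(\mathcal L^{I_1}h,Z^{I_2}u)=\widehat Z^If .
\]
Let $u_k$, $h_k$, $f_k$ be the maxima over $|I|=k$ of $E(Z^Iu)$, $E(\mathcal L^Ih)$, $\|\widehat Z^If\|_*$. Commute with at most six more fields, and apply the energy inequality for $\Box+h^{\mu\nu}\partial_\mu\partial_\nu$. As long as $E(u)\log T$ is small, \eqref{bil} and the remark after it give
\[
u_k(t)\le\bar u_k(t):=Cu_k(2)+C\int_2^t\Big(f_k+\frac{(h*u)_k+(h\sharp u)_k}{t'}\Big)\,dt' .
\]

Take $\lambda(t)=(2K)^{-1}t^{-1/\log T}\approx K^{-1}$, and restrict the sums $[\,\cdot\,]_m$ to $k\le k_0$. Expanding $g$ in a power series and using the first estimate in \eqref{bil}, we get $[h]_0\lesssim[u]_0$ when $[u]_0$ is small. Also $[f]_0\lesssim\delta/(t\log T)$. By Lemma \ref{lemseq},
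\[
\frac{d}{dt}[\bar u]_0\le-\frac{[\bar u]_1-[\bar u]_0}{t\log T}+\frac{C\delta}{t\log T}+\frac{CK}{t}[\bar u]_0[\bar u]_1 .
\]
While $CK\log T\,[\bar u]_0\le1$, the terms with $[\bar u]_1$ have a nonpositive sum, and Gronwall's inequality gives $[\bar u]_0\le C\delta$. If $c$ is small, a continuity argument extends this bound to the whole interval of existence in $[2,T]$, uniformly in $k_0$. A smooth solution persists as long as its $C^2$ norm is small \cite[Section 6.4]{Ho}, so it exists up to time $T$. The pointwise bound follows from \eqref{KS}. \qed

\subsection{Proof of Lemma \ref{lemW}}
Put $\tau_*=20\log A$ and $\mathcal M=(-\infty,\log20A]\times\SS^2$.

\medskip
{\bf Step 1}: {\it A first order system}.
We regard $b,v,w,p,a$ as independent unknowns. We impose $\partial_yw=ab$, $\partial_yv=\nabla(ab)$, $\partial_yp=\nabla a^2$, and the last two equations of \eqref{R}, with $\nabla\cdot\ell$ replaced by $\dot\ell\cdot v-g^{ij}\partial_ip_j$. Let $D=r\nabla=\omega X_0+\nabla_\omega$. In the variables \eqref{scaled} these equations read
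\begin{equation}\label{first}
\begin{aligned}
2\,\ell\cdot D\beta+r^{-1/2}g^{ij}\big(aD_iV_j-\beta D_iP_j\big)&=R,\\
-g^{ij}\partial_yV_j+r^{-1/2}g^{ij}\big(aD_j\beta+\beta D_j\alpha\big)&=r^{-1/2}g^{ij}\omega_j\,a\beta,\\
\partial_yW&=r^{-1/2}a\beta,\\
\partial_yP-2r^{-1/2}aD\alpha&=0,\\
\ell\cdot D\alpha&=\tfrac14\Gamma\beta,
\end{aligned}
\end{equation}
where
\begin{align*}
R={}&\big(2\,\ell\cdot\omega+g^{ij}(\delta_{ij}-\omega_i\omega_j)\big)\beta\\
&+r^{-1/2}\big(\tfrac32a\,g^{ij}\omega_iV_j-\tfrac12\beta g^{ij}\omega_iP_j-\beta\,\dot\ell\cdot V\big)-\tfrac12r^{-1}a\,\dot g^{ij}V_iV_j .
\end{align*}
All the coefficients are analytic functions of $\omega$ and of
\[
\zeta=r^{-1/2}(e^{y/2},Y).
\]
At $\zeta=0$ we have $\ell=\omega$, $g^{ij}=-\delta^{ij}$ and $\Gamma=G$, so the first bracket in $R$ vanishes.

Recall that $\partial_y=X_0+X_1$, and write the left-hand side of \eqref{first} as $\sum_{j=0}^4S^jX_jY$. By inspection:
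\begin{itemize}
\item[-] each $S^j$ is upper triangular with respect to $(Y_1,Y_2,Y_3)$, with symmetric diagonal blocks;
\item[-] $S^0=\mathrm{diag}(2,1,\dots,1)$ at $\zeta=0$;
\item[-] $S^1$ is block diagonal and nonnegative, because $D$ has no $X_1$ component.
\end{itemize}
Multiplying by $(S^0)^{-1}$ we obtain, for small $\zeta$,
\begin{equation}\label{sys}
X_0Y+\Pi X_1Y=\mathcal NY+\sum_{j=1}^4\big(M_{\rm d}^j+M^j_{\rm u}\big)X_jY+M^0Y .
\end{equation}
Here $\Pi$ is the projection onto the components $(V,W,P)$, and $\mathcal NY=(0,0,\frac14G\beta)$. The matrices $M$ are analytic in $(\omega,\zeta)$ and vanish at $\zeta=0$. The $M^j_{\rm d}$ are block diagonal, and the $M^j_{\rm u}$ are strictly block upper triangular.

\medskip
{\bf Step 2}: {\it Existence and Gevrey bounds}.
For a function $f$ on $\mathcal M$ let $|f|_k=\max_{|I|=k}\|X^If\|_{H^4(\mathcal M)}$, over words in $X_1,\dots,X_4$. We write $[f]_m$ for the sum of Lemma \ref{lemseq} formed with this sequence and with
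\[
\lambda(\tau)=e^{1/\tau}/(4K).
\]
Since $\lambda'=-\tau^{-2}\lambda$, for $\tau'\ge\tau_*$ and $k\geq0$ we have
\begin{equation}\label{gain}
\sup_{\tau\ge\tau'}\lambda(\tau)^k+\int_{\tau'}^\infty(k+1)\lambda(\tau)^k\,\frac{d\tau}{\tau^2}\le3\lambda(\tau')^k .
\end{equation}
Define
\begin{gather*}
\|Y\|=[Y_1]_2+[Y_2]_{5/2}+\tau^{-3}[Y_3]_3,\qquad
\|Y\|'=[Y_1]_3+[Y_2]_{7/2}+\tau^{-3}[Y_3]_4,\\
\tn{Y}=\sup_{\tau\geq\tau_*}\|Y\|+\int_{\tau_*}^\infty\|Y\|'\,\frac{d\tau}{\tau^2}.
\end{gather*}
The data are supported in $0\le y\le\log20A$. So \eqref{Wdata} gives $\|Y(\tau_*)\|\lesssim K^6$.

Let $\mathcal K$ be the set of continuous functions $\bar Y$ on $\cD(A)$ that vanish for $y\le0$ and satisfy $\tn{\bar Y}\le K^7$ and, in the Lipschitz sense, $|X_0\bar Y|\le K^8\tau^3$. This set is convex. By the Arzel\`a--Ascoli theorem and Fatou's lemma it is compact in $C([\tau_*,\infty);C^\infty(\mathcal M))$, with the topology of locally uniform convergence.

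Given $\bar Y\in\mathcal K$, evaluate the matrices $M$ at $\bar\zeta=r^{-1/2}(e^{y/2},\bar Y)$, and let $Y$ solve, with the given data,
\begin{equation}\label{lin}
X_0Y+\Pi X_1Y-\sum_jM^j_{\rm d}X_jY=H:=\mathcal N\bar Y+\sum_jM^j_{\rm u}X_j\bar Y+M^0\bar Y .
\end{equation}
We show that $Y\in\mathcal K$.

We have $r^{-1/2}=e^{(y-\tau)/2}$ and $e^y\le20e^{\tau/20}$. Since $H^4(\mathcal M)$ is an algebra, Lemma \ref{lemseq} and a power series expansion give, for each of the matrices $M$ and $0\le m\le3$,
\begin{equation}\label{coef}
[M]_m\lesssim[\bar\zeta]_m\lesssim e^{-9\tau/20}\big(1+[\bar Y]_m\big),\qquad [\bar Y]_2\le\tau^3K^7,\qquad[\bar Y]_3\le\tau^3\|\bar Y\|' .
\end{equation}
If $\eta_0$ is small and $A$ is large, every factor $CK^C\tau^C$ below is at most $e^{\tau/20}$.

The system \eqref{lin} splits into its three blocks, and it is symmetrized by the diagonal blocks of $S^0$. To solve it, extend its symmetric form to $\R\times\SS^2$, solve there, and restrict to $\mathcal M$. In the energy identity on a set $\{y\le y_1\}$, the boundary term has the favorable sign because $S^1\ge0$. Hence the solution on $\mathcal M$ is unique and vanishes for $y\le0$. Since $\|\bar\zeta\|_{H^4}+\|X_0\bar\zeta\|_{L^\infty}\le e^{-2\tau/5}$, the $H^4$ energy inequality holds with a constant independent of $\tau$. We apply it to $X^IY_i$. The commutator $[X^I,X_j]$ is a signed sum of at most $|I|$ words of length $|I|$, and it vanishes for $j=1$. Therefore
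\begin{equation}\label{energy}
|Y_i(\tau)|_k\lesssim|Y_i(\tau_*)|_k+\int_{\tau_*}^\tau\Big(|H_i|_k+\big(|M_{\rm d}|\,\sharp\,|Y_i|\big)_k+k\,|M_{\rm d}|_0|Y_i|_k\Big)\,d\tau' .
\end{equation}

Let $(m_1,m_2,m_3)=(2,\frac52,3)$ be the indices in $\|\cdot\|$. The block $H_i$ contains derivatives of $\bar Y_l$ only for $l>i$. In that case $m_i+\frac32\le m_l+1$, and so
\[
[X_j\bar Y_l]_{m_i}\lesssim K[\bar Y_l]_{m_l+1}\le K\tau^3\|\bar Y\|' .
\]
The undifferentiated factors are controlled by \eqref{coef}, because $m_3\le m_1+1$. These two inequalities between the indices are where the exponent $3/2$ is used. By Lemma \ref{lemseq} we obtain
\[
\|H\|\le C\tau^{-3}\|\bar Y\|'+e^{-2\tau/5}\big(1+\|\bar Y\|'\big),
\]
where the first term comes from $\mathcal N\bar Y$. In the same way, the weighted sum of the last two terms in \eqref{energy} is at most $e^{-2\tau/5}\big(\|Y\|'+(1+\|\bar Y\|')\|Y\|\big)$. Summing \eqref{energy} with the help of \eqref{gain}, we get
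\[
\tn{Y}\le CK^6+C\tau_*^{-1}K^7+\tfrac12\tn{Y}.
\]
To absorb the last term, we first restrict the norms of $Y$ to $k\le k_0$ and to a bounded interval of $\tau$, as Lemma \ref{lemseq} allows. We conclude that $\tn{Y}\le K^7$ for large $A$. Then \eqref{lin} gives $|X_0Y|\le CK^7\tau^3\le K^8\tau^3$, so $Y\in\mathcal K$.

The map $\bar Y\mapsto Y$ is continuous, by the compactness of $\mathcal K$ and uniqueness for \eqref{lin}. By the Schauder--Tychonoff theorem it has a fixed point. This is a solution of \eqref{sys}, and it is smooth in $\tau$ by the equation. Lemma \ref{lemG}(iv) gives
\begin{equation}\label{Yall}
Y=\cO(\tau^3)\qquad\text{on }\cD(A).
\end{equation}
The terms of \eqref{sys} that contain a matrix $M$ are bounded pointwise by $e^{-2\tau/5}$. This proves \eqref{W2}.

\medskip
{\bf Step 3}: {\it Return to \eqref{R}}.
Every point of $\cD(A)$ is joined to $\cS(A)$ by a segment on which $x$ is fixed and $y$ decreases. Define $\Theta$ by integrating $\partial_y\Theta=a^2$ along these segments. By \eqref{first}, the functions $\nabla\Theta-p$ and $\nabla w-v$ are independent of $y$. They vanish on the slice by \eqref{adm}, since the slice is a graph over $x$. Next,
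\[
\partial_y\big(g^{\mu\nu}(w)\xi_\mu\xi_\nu\big)=a\,(\Gamma b-4\,\ell\cdot\nabla a)=0 .
\]
So all the equations in \eqref{R} hold.

For $\tau\le K$, the functions $\partial_y\theta=2e^{y/2}\alpha+\alpha^2$ and $\partial_y(rw)=a\beta$ vanish for $y\le0$ and are $\cO(e^{y/2})$, by \eqref{Yall}. The segments have length at most $K$. Parametrizing them by $[0,1]$ and using \eqref{Wdata} and Lemma \ref{lemG}(iii), we obtain \eqref{W1}.

\medskip
{\bf Step 4}: {\it The zeros of $a$}.
Along the integral curves of $\ell$, the last two equations of \eqref{R} are a linear homogeneous system for $(a,b)$. These curves keep $y$ fixed, and they lead back to $\cS(A)$ because $\ell$ is close to $\omega$. Hence $(a,b)\ne(0,0)$ everywhere.

Suppose that $\{a=0\}$ has positive measure. At a point of density, $a$ vanishes to infinite order. So does $\Gamma=4\,\ell\cdot\nabla a/b$. On the other hand, $G$ is analytic on $\SS^2$ and not identically zero. So for some $k_1$, the sum of the absolute values of its angular derivatives of order at most $k_1$ is bounded below. The function $\Gamma-G$ is analytic in $(\omega,\zeta)$ and vanishes at $\zeta=0$. By \eqref{Yall}, its derivatives of order at most $k_1$ are bounded by $e^{-2\tau/5}$. For large $A$ this is a contradiction. \qed

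\subsection{Proof of Lemma \ref{lemD}}
On the image of $\Phi$ we have $\log q=y+\log(1+e^{-y}\theta)$. By Lemma \ref{lemG}, $w=u\circ\Phi=\cO(\sigma e^{y/2}/r)$.

Write $p=(1+\varrho)\omega+p^\perp$, with $p^\perp\cdot\omega=0$. The first identity in \eqref{adm} is equivalent to
\[
p^\perp=r^{-1}\nabla_\omega\theta,\qquad a^2=e^y+X_1\theta+r\varrho .
\]
The eikonal equation has a unique small root $\varrho$. This root is analytic in $(\omega,w,p^\perp)$ and vanishes when $w=0$ and $p^\perp=0$. Thus $p-\omega=\cO(\sigma e^{y/2}/r)$ and $a^2=e^y+\cO(\sigma e^{y/2})>0$, so that $\alpha=\cO(\sigma)$.

Define $b$ and $v$ by \eqref{induced}. The second identity in \eqref{adm} then follows from the chain rule. By \eqref{fields},
\[
\partial_tu=\cO(\sigma q^{-1/2}r^{-1}),\qquad(\nabla+\omega\partial_t)u=\cO(\sigma q^{1/2}r^{-2}).
\]
Hence $\beta=\cO(\sigma)$, and $V,W,P$ are $\cO(\sigma e^{y/2}r^{-1/2})$.

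The image of $\Phi$ has conormal $\xi+(0,a^2\omega/r)$. Its squared length for $g$ is $a^2r^{-1}(2\,\ell\cdot\omega+a^2r^{-1}g^{ij}\omega_i\omega_j)$, which is positive. So the image is spacelike. \qed

\subsection{The induction on scales}\label{secind}
Let $N\ge2$ and $0<\eta\le\min(\eta_0,1/(20N))$ be constants, to be fixed in terms of $g$. Put
\[
A_{-1}=0,\qquad A_0=\e^{-10},\qquad A_{n+1}=A_n^N\quad(n\ge0),
\]
\[
K_n=A_n^\eta,\qquad\tau_n=20\log A_n,\qquad T_n=A_n^{21},\qquad\cS_n=\cS(A_n),\qquad\cD_n=\cD(A_n).
\]
We prove the following statement $(\mathrm H_n)$ by induction. Solutions are understood to vanish on all of $\{q\le1\}$.
\begin{itemize}
\item[(a)] There is a conservative solution $u_n$ of \eqref{eq} for $2\le t\le T_n$. On $\{q\ge A_n/2\}$ it is smooth, and $|Z^Iu_n|\le K_n^{|I|+1}(|I|!)^{3/2}q^{1/2}/t$.
\item[(b)] There are admissible data on $\cS_n$, trivial for $y\le0$, that satisfy \eqref{Wdata} with $K=K_n$. Where $e^y>A_{n-1}$, they are induced by $u_n$.
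\item[(c)] Let $n\ge1$. Where $e^y\le2A_{n-1}$, these data are the trace of the solution on $\cD_{n-1}$ given by Lemma \ref{lemW}. That solution satisfies $u_n\circ\Phi=w$ on $\cD_{n-1}\cap\{\tau\le\tau_n,\ e^y\le2A_{n-1}\}$.
\end{itemize}

\medskip
{\bf Step 0}: {\it The case $n=0$}.
Here $K$ is a large constant that depends on $g$ and $C_0$. We apply Lemma \ref{lemG}(iv) to the first order system for $(u,\partial u)$ at $t=2$. This gives the hypothesis of Lemma \ref{lemI} with $f=0$ and $\delta=C\e$, and with a fixed Gevrey constant. Since $\e\log T_0\to0$, we obtain a smooth solution
\begin{equation}\label{u0}
u_0=\cO(\e q^{1/2}/t),\qquad 2\le t\le T_0 .
\end{equation}
Lemma \ref{lemD}, with $\theta=0$ and $\sigma=\e$, gives the data for $y\ge0$. For $y\le0$ the same formulas give trivial data. As $K_0\to\infty$ when $\e\to0$, $(\mathrm H_0)$ follows.

\medskip
Now assume $(\mathrm H_n)$, and write $A=A_n$, $K=K_n$. If $\e$ is small, then $2\log T_{n+1}\le K$ for all $n$. Only finitely many exponents $C$ occur below, and they do not depend on $n$, $N$ or $\eta$. We take $\eta$ so small that $K^C\le A^{1/20}$ for all of them.

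\medskip
{\bf Step 1}: {\it Extension in the wave zone}.
Lemma \ref{lemW} gives a solution of \eqref{R} on $\cD_n$. The bounds \eqref{W1} apply whenever $r\le T_{n+1}$. If in addition $e^y\ge A/4$, they give
\begin{equation}\label{graph}
a>0,\qquad\Theta-r=e^y\big(1+\cO(A^{-1/2})\big).
\end{equation}

The slice $\cS_n$ is the graph of $y_*(x)=\tau_n-\log r$ over $\{r\ge A^{19}/20\}$. We define a function $\bar u$ on
\[
\{q<15A,\ 2\le t\le T_{n+1}\}
\]
as follows. At points that lie above the hypersurface $\Phi(\cS_n)$, we set $\bar u\circ\Phi=w$. By \eqref{graph}, all such points are in $\Phi(\cD_n)$. At all other points we set $\bar u=u_n$; there, $t\le T_n$ or $q\le1$. The edge of $\Phi(\cS_n)$ lies in $\{q>19A\}$, outside the region considered.

We claim that $\bar u$ is a conservative solution. By Lemma \ref{lempush}, we only need to check this near $\Phi(\cS_n)$. There are two overlapping cases.

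Suppose first that $e^{y_*(x)}>A_{n-1}$. The two pieces are smooth up to the hypersurface, which is spacelike. They have the same Cauchy data on it, by \eqref{du} and \eqref{induced}. The equation then shows that all their derivatives agree there, so $\bar u$ is smooth.

Suppose next that $e^{y_*(x)}<2A_{n-1}$. By (c), the solutions on $\cD_{n-1}\cap\{\tau\le\tau_n\}$ and on $\cD_n$ have the same Cauchy data for \eqref{sys}. So they join to a smooth solution of \eqref{R} on $\tau_{n-1}-\log r\le y\le\log20A$. Lemma \ref{lempush} applies to this solution, and the claim follows.

On $\{A/2\le q<15A\}$ the function $\bar u$ is smooth, and
\begin{equation}\label{slab}
\bar u=\cO(A^{1/2}/t).
\end{equation}
Where $\bar u=u_n$, this is (a). Above $\Phi(\cS_n)$, it follows from \eqref{W1}, \eqref{graph} and Lemma \ref{lemG}(iii).

\medskip
{\bf Step 2}: {\it Extension to the interior}.
Put $T=T_{n+1}/A$ and $\widetilde q=(t^2-r^2)/(2t)$. On $\{q\geq1/2\}$ we have $q/2\le\widetilde q\le q$ and $\widetilde q=\cO(q)$. Let $\chi$ be a cutoff that is supported in $(1,7)$ and equals $1$ near $[2,6]$. For $2\le t\le T$ set
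\[
\psi(t,x)=\chi(\widetilde q\,)\,\bar u(At,Ax).
\]
Then $\psi$ is supported in $\{1\le q\le14\}$ and vanishes near $t=2$. By \eqref{slab}, $\psi=\cO(A^{-1/2}/t)$. In the coordinates $(r,q,\omega)$ we have
\[
\Box\psi=r^{-1}(2\partial_q\partial_r-\partial_r^2)(r\psi)-r^{-2}\Delta_\omega\psi .
\]
We use this formula where $r\ge q$; on the rest of the support $t$ is bounded. It follows that $\cP(\psi)=\cO(A^{-1/2}/t^2)$.

Since $\cP(\psi)=0$ for $\widetilde q$ near $[2,6]$, we can write $\cP(\psi)=f+f'$, where $f$ is supported in $\{\widetilde q\le2\}$ and $f'$ in $\{\widetilde q\ge6\}$. At time $t$ the support of $f$ has volume $O(t^2)$. So Lemma \ref{lemI} applies to $\cP(\widetilde u)=f$ with zero data, with $\delta=K^CA^{-1/2}$ and with $K^C$ in place of $K$. We obtain
\begin{equation}\label{utilde}
\widetilde u=\cO(A^{-1/2}q^{1/2}/t),\qquad 2\le t\le T .
\end{equation}

The functions $\widetilde u$ and $\psi$ have the same data, and they solve the same equation in the region
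\[
\{q\le6-\log t/\log T\}.
\]
The boundary of this region moves outward with speed $1+1/(t\log T)$. By \eqref{utilde}, the speed of propagation there is at most $1+K^CA^{-1/2}/t$, which is smaller. By uniqueness for smooth solutions, $\widetilde u=\psi$ for $q\le5$. On $\{4<q<5\}$ we have $\chi(\widetilde q\,)=1$, and on $\{q>4\}$ we have $f=0$. Therefore
\[
u_{n+1}(t,x)=\begin{cases}\bar u(t,x),&q<5A,\\ \widetilde u(t/A,x/A),&q>4A,\end{cases}
\]
is a well-defined conservative solution for $2\le t\le T_{n+1}$. By \eqref{slab} and \eqref{utilde}, it is smooth on $\{q\ge A/2\}$, and there
\begin{equation}\label{unew}
u_{n+1}=\cO(q^{1/2}/t).
\end{equation}

\medskip
{\bf Step 3}: {\it New data}.
Let $\chi_1$ be a cutoff that equals $1$ on $(-\infty,3]$ and $0$ on $[4,\infty)$. On $\cS_{n+1}$ we take $\chi_1(e^y/A)\,\theta$ as the new function $\theta$, where the old one comes from the solution on $\cD_n$. By \eqref{W1} it is $\cO(e^{y/2})$.

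For $e^y>A$ we take the data induced by $u_{n+1}$. They exist by \eqref{unew} and Lemma \ref{lemD} with $\sigma=1$. For $e^y\le2A$ we take the trace of the solution on $\cD_n$. On the overlap this trace is admissible, and it satisfies \eqref{induced} by \eqref{du} and \eqref{graph}. So the two definitions agree.

The new data satisfy $Y=\cO(1)$ and $\theta,rw=\cO(e^{y/2})$. We now fix $N$ to be at least as large as the exponents in these bounds and in \eqref{unew}. We then fix $\eta$, and finally $\e_0$. Since $K_{n+1}=K^N$, we have proved $(\mathrm H_{n+1})$.

\medskip
{\bf Step 4}: {\it Conclusion}.
By construction, $u_{n+1}$ can differ from $u_n$ only above $\Phi(\cS_n)$ or in $\{q\ge5A_n\}$. In particular $u_{n+1}=u_n$ for $t\le A_n$. So $u=\lim u_n$ is a conservative solution for all $t\ge2$, and it equals $u_0$ near $t=2$. It is locally $C^{1/2}$ and smooth off a closed null set, by Lemma \ref{lempush}. Property (iii) follows from the local energy law and the support of $u$.

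It remains to prove the decay. By \eqref{u0}, $|u_0|\le C\e t^{-1/2}$. The pieces added at stage $n$ lie in $\{t\ge A_n\}$. By \eqref{W1} and \eqref{unew}, they are bounded by $K_n^Ct^{-1/2}\le t^{-9/20}$. This is at most $\e t^{-1/3}$, because $t\ge\e^{-10}$. The proof of Theorem \ref{th1} is complete. \qed

\bigskip
\section{Proof of Theorem \ref{th2}: Singularities and Nonlinear Asymptotics}\label{secproof2}

We first record what the construction gives in characteristic variables. Let
\[
\cD=\bigcup_{n\ge0}\{\tau_n\le\tau\le\tau_{n+1},\ e^y\le A_n\}.
\]
By (c), the solutions on the sets $\cD_n$ join to a smooth solution of \eqref{R} on $\cD$. It satisfies \eqref{W2} and $(a,b)\ne(0,0)$. We claim that
\begin{equation}\label{global}
u\circ\Phi=w\ \text{ on }\cD,\qquad u\text{ is smooth outside }\ \Sigma:=\Phi(\cD\cap\{a=0\}).
\end{equation}

Indeed, consider the $n$-th piece of $\cD$, with $y\ge0$. There $w=u_{n+1}\circ\Phi$. The image of this piece lies in $\{q\le2A_n,\ r\le A_{n+1}^{20}\}$. None of its points is above $\Phi(\cS_{n+1})$: this follows from the monotonicity of $\Theta$ in $y$ where that slice has $e^y\le2A_n$, and from \eqref{graph} elsewhere. The later slices lie over $\{r>A_{n+1}^{20}\}$. So the later steps do not change the solution at these points. For the second assertion, a point where $u_{n+1}$ is not smooth is either such a point for $u_n$ that is not on or above $\Phi(\cS_n)$, or the image of a zero of $a$ in $\cD_n$. By \eqref{graph}, these zeros have $e^y<A_n/4$. Those with $\tau>\tau_{n+1}$ are mapped on or above $\Phi(\cS_{n+1})$, where the solution is replaced at the next step. This proves \eqref{global}.

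\subsection{The first singularity}
The function $G$ is nonzero on a dense open subset of $\SS^2$, and $F\not\equiv0$ has compact support. So $G\,\partial_qF$ takes both signs, and the right-hand side $s_*$ of \eqref{lifespan} is positive and finite.

By Lemma \ref{lemI}, \eqref{bil} and the energy inequality, $E(u_0-\e u^{\rm lin})\lesssim\e^2\log T_0$. By \eqref{KS}, \eqref{fried} and \eqref{induced}, it follows that
\begin{equation}\label{start}
\beta/a=\e\,\partial_qF(e^y,\omega)+o(\e)
\end{equation}
uniformly on $\cS_0$. The same holds on $\cS_n\cap\{e^y>A_{n-1}\}$ for $n\ge1$. Indeed, $F=0$ there, and $|\beta/a|\lesssim K_nA_{n-1}^{-1/2}\le\e^3$.

Fix $y\ge0$ and $\omega$. The corresponding half-line in $\cD$ starts at a point $s=s_0$ of one of these sets, and $a(s_0)\ge1/2$. Integrating \eqref{W2}, we find
\[
a(s)=a(s_0)+\tfrac14G\beta(s_0)(s-s_0)+O\big(e^{-\tau_0/3}(1+s)\big).
\]
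On the support of $F$ we have $\e s_0\le\e\tau_0\to0$. Hence \eqref{start} gives
\[
\frac{a(s)}{a(s_0)}=1+\frac{\e s}4\,G(\omega)\,\partial_qF(e^y,\omega)+o(1),
\]
uniformly for $\e s\le2s_*$. So for any fixed $\delta\in(0,s_*)$ and small $\e$, the function $a$ has no zero with $\e s\le s_*-\delta$, and it has a zero with $\e s\le s_*+\delta$. All zeros with $\e s\le2s_*$ have $e^y\le3$.

The set $\Sigma$ is closed. Let $T_\e$ be the minimum of $t$ on it. Since $r\le\Theta\le2r$ on $\cD$, we have $\e\log T_\e\to s_*$, and $u$ is smooth for $t<T_\e$ by \eqref{global}. Take a zero of $a$ at which $\Theta=T_\e$, and approach it with $y,\omega$ fixed and $r$ increasing. Along this path $\Theta<T_\e$, because $\omega\cdot p>0$. Thus $a\neq0$ on it, and $|\partial_tu|=|b/a|\to\infty$. This proves (i).

\subsection{The asymptotic profile}
By \eqref{W2}, there are continuous functions $a_\infty,\beta_\infty$ of $(y,\omega)\in\R\times\SS^2$ such that, on $\cD$,
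\begin{equation}\label{conv}
|\beta-\beta_\infty|+|a-\bar a|\lesssim e^{-\tau/3},\qquad\text{where}\quad \bar a=a_\infty+\tfrac14Gs\beta_\infty .
\end{equation}
For $y\le0$ we have $a_\infty=e^{y/2}$ and $\beta_\infty=0$. Evaluating \eqref{conv} at $\tau=\tau_n$ and using \eqref{Wdata}, we get
\begin{equation}\label{size}
|\beta_\infty|\lesssim K_n,\qquad|\bar a-e^{y/2}|\lesssim K_n^2\qquad\text{for } e^y\le A_n,\ |s|\le\tau_{n+1}.
\end{equation}
Define
\begin{equation}\label{profile}
\bar q(s,y,\omega)=\int_{-\infty}^y\bar a^2\,dy',\qquad\bar U(s,y,\omega)=\int_{-\infty}^y\bar a\,\beta_\infty\,dy' .
\end{equation}
By \eqref{size}, $\bar q(s,\log A_n,\omega)\ge A_n/2$ for $|s|\le\tau_{n+1}$. So $\bar q$ is nondecreasing in $y$ and has range $(0,\infty)$. As in \eqref{holder}, the formulas
\begin{equation}\label{profile2}
\cU(s,\bar q(s,y,\omega),\omega)=\bar U(s,y,\omega),\qquad\cU=0\ \text{ for }q\le1,
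\end{equation}
define a continuous function. As in Lemma \ref{lempush}, its weak derivative $\partial_q\,\cU$ is locally square integrable and equals $\beta_\infty/\bar a$ where $\bar a\neq0$.

We check \eqref{HS}. If $G(\omega)=0$, then $\cU$ does not depend on $s$ and there is nothing to prove. Otherwise $\{\bar a=0,\ \beta_\infty\ne0\}$ is a null set in the $(s,y)$ plane. By \eqref{profile}, $\partial_s\bar q=\frac12G\bar U$. So if $\varphi(s,q)$ is a test function and $\widetilde\varphi=\varphi(s,\bar q)$, then $2\partial_s\widetilde\varphi=2\partial_s\varphi+G\,\cU\,\partial_q\varphi$. The weak forms of the two equations in \eqref{HS} become
\[
\int\big(2\bar a\beta_\infty\,\partial_s\widetilde\varphi+\tfrac12G\beta_\infty^2\,\widetilde\varphi\big)\,ds\,dy=0,\qquad
\int\beta_\infty^2\,\partial_s\widetilde\varphi\,ds\,dy=0 .
\]
Both hold, since $\partial_s\bar a=\frac14G\beta_\infty$ and $\beta_\infty$ is independent of $s$.

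Finally we prove \eqref{asy} with $\gamma=1/(40N)$. Let $r$ be large, and choose $n$ with $\tau_n\le s=\log r<\tau_{n+1}$. Then
\[
A_n\le r^{1/20},\qquad r^\gamma\le A_n^{1/2}.
\]
The half-line $\{e^y\le A_n\}$ over the point $x$ lies in $\cD$. On it, $\Theta-r=\int_{-\infty}^ya^2$ and $rw=\int_{-\infty}^ya\beta$. By \eqref{conv} and \eqref{size},
\begin{equation}\label{close}
|\Theta-r-\bar q|+|rw-\bar U|\lesssim r^{-1/3}A_n\le r^{-1/4}.
\end{equation}
If $t-r\le1$, both terms on the left of \eqref{asy} vanish. If $1\le t-r\le r^\gamma$, there is $y\le\log A_n$ with $\Theta(y,x)=t$, because $\bar q\ge A_n/2$ at $y=\log A_n$. By \eqref{global}, \eqref{close} and the Cauchy--Schwarz inequality,
\[
|ru(t,x)-\cU(s,t-r,\omega)|\le|rw-\bar U|+|t-r-\bar q|^{1/2}\Big(\int_0^{\log A_n}\beta_\infty^2\,dy\Big)^{1/2}\lesssim r^{-1/8}K_n^2 .
\]
Since $K_n^2\le r^{1/400}$, this is at most $r^{-\gamma}$ for large $r$. This proves (ii). \qed

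\end{document}
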